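\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{question}{Question}[section]
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}}

\begin{document}
\title{On the Hardy spaces of a domain in terms of harmonic measure and length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\C$ be compact and let $D$ be the component of $\widehat\C\setminus E$ containing $\infty$. We consider Painlev\'e's problem for Hardy spaces: when does $H^p(D)$ contain a nonconstant function? We prove that if $E$ has positive length, then some nonconstant function belongs to $H^p(D)$ for every finite $p$. No rectifiability or regularity is assumed, and for bounded functions the statement is false. More generally, the supremum of the exponents for which $H^p(D)$ is nontrivial is at least
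\[\sup_\mu\ \liminf_{\alpha\to+\infty}\frac{\log\omega_D(\infty,F_\alpha)^{-1}}{\log\alpha},\qquad F_\alpha=\Big\{z\in D:\ \sup_{r>0}\frac{\mu(B(z,r))}{r}>\alpha\Big\},\]
where $\mu$ ranges over the probability measures on $E$ and $\omega_D$ is harmonic measure. For point masses the lower limit is a Hardy number. We prove equality for uniformly disconnected sets and for subsets of a line. For $0<p<1$ we construct a removable set of dimension $p$, which shows that a bound of Bj\"orn is sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper concerns the existence of nonconstant functions in the Hardy spaces of a plane domain. For a domain $D\subset\widehat\C$ and $0<p<\infty$, the space $H^p(D)$ of Parreau \cite{Pa} and Rudin \cite{Ru} consists of the holomorphic functions $f$ on $D$ for which $|f|^p$ has a harmonic majorant. The harmonic measure of an open set $F\subset D$ is
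\[\omega_D(z,F)=\inf\{s(z):\ s\ge0\text{ is superharmonic on }D,\ s\ge1\text{ on }F\},\]
that is, the probability that Brownian motion from $z$ enters $F$ before leaving $D$. Length means the Hausdorff measure $\Ha^1$. It has the same null sets as the Hausdorff content $\Ha^1_\infty$.

The Hardy number ${\tt h}(\Omega)$ of a domain $\Omega\subset\C$, defined by Hansen \cite{Han}, is the supremum of those $p$ for which the identity function lies in $H^p(\Omega)$. Using work of Ess\'en \cite{Es}, Kim and Sugawa \cite{KS} showed that if $0\in\Omega$, then
\begin{equation}\label{ks}
{\tt h}(\Omega)=\liminf_{\alpha\to+\infty}\frac{\log\omega_\Omega(0,\{w\in\Omega:|w|>\alpha\})^{-1}}{\log\alpha}.
\end{equation}
Karafyllia \cite{Ka} proved that for simply connected $\Omega$ the numerator may be replaced by a hyperbolic distance. These results deal with one given function. For an infinitely connected domain there is a prior question, namely whether $H^p$ contains any nonconstant function at all.

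From now on $E\subset\C$ is a non-polar compact set and $D$ is the component of $\widehat\C\setminus E$ containing $\infty$. We write $\|f\|_p^p$ for the value at $\infty$ of the least harmonic majorant of $|f|^p$, and $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. The set $E$ is \emph{removable} for $H^p$ if $H^p(D)$ contains only constants. We put
\[{\tt p}(E)=\sup\{p>0:\ E\text{ is not removable for }H^p\},\qquad\sup\emptyset=0.\]

For bounded functions, the description of the removable sets is Painlev\'e's problem, which was solved by Tolsa \cite{T2}. In that case a subset of a rectifiable curve is removable exactly when it has length zero. This was Denjoy's conjecture, and it follows from a theorem of Calder\'on \cite{Ca}. Rectifiability is essential: the four-corner Cantor set has positive length and is removable for bounded functions \cite{Ga}, and by David's theorem \cite{Da} so is every purely unrectifiable compact set of finite length.

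Much less is known for finite $p$. Hasumi \cite{Has} proved that different exponents give different classes of removable sets. For $p\ge1$, a subset of a line is removable exactly when it has length zero (see Heins \cite{Hei} and Hejhal \cite{Hej}). Subsets of more general curves were studied by {\O}ksendal \cite{Ok} and Bj\"orn \cite{B2}. For arbitrary sets, Bj\"orn \cite{B1} showed that $E$ is not removable if $\dim E>\min\{1,p\}$. When $p\ge1$, these metric conditions for non-removability already produce a bounded function, so they say nothing about purely unrectifiable sets of finite length. Our main result is that for finite $p$ the conclusion of Denjoy's conjecture needs no rectifiability.

\begin{theorem}\label{main}
Let $E\subset\C$ be a compact set of positive length. Then $E$ is not removable for $H^p$ for any $p<\infty$. More precisely, there is a holomorphic function $f$ on $D$ such that $f(\infty)=0$, $f'(\infty)=\Ha^1_\infty(E)$ and
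\[\|f\|_p\le Cp^5\quad\text{for every }p\ge1,\]
where $C$ is an absolute constant.
\end{theorem}

Subsets of a line show that length is the exact threshold for every $p\ge1$. The four-corner set shows that $p^5$ cannot be replaced by a constant.

Sets of length zero need not be removable (see \cite{Hej}, \cite{Has}), and for them harmonic measure enters the statement. For a probability measure $\mu$ on $E$ let
\[M\mu(z)=\sup_{r>0}\frac{\mu(B(z,r))}{r},\qquad F_\alpha=\{z\in D\cap\C:M\mu(z)>\alpha\},\]
where $B(z,r)$ is an open disk, and define
\[{\tt h}(\mu)=\liminf_{\alpha\to+\infty}\frac{\log\omega_D(\infty,F_\alpha)^{-1}}{\log\alpha}.\]
If $\mu$ is the point mass at $a$ and $\psi_a(z)=1/(z-a)$, then $M\mu=|\psi_a|$, so by (\ref{ks}) the number ${\tt h}(\mu)$ is the Hardy number of $\psi_a(D)$. At the other extreme, a set of positive length carries a measure with $M\mu$ bounded, and then ${\tt h}(\mu)=+\infty$.

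\begin{theorem}\label{lower}
For every $E$ and every probability measure $\mu$ on $E$, we have ${\tt p}(E)\ge{\tt h}(\mu)$.
\end{theorem}

The set $E$ is \emph{uniformly disconnected} if there is $L$ such that, for all $r>0$, each component of the open $r$-neighborhood of $E$ has diameter at most $Lr$.

\begin{theorem}\label{equal}
Let $E$ be uniformly disconnected or contained in a line. If $E$ is not removable for $H^p$, then it carries a probability measure $\mu$ with $\omega_D(\infty,F_\alpha)=O(\alpha^{-p})$. Consequently,
\begin{equation}\label{formula}
{\tt p}(E)=\sup_\mu{\tt h}(\mu).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor1}
If $E\subset\R$ has length zero, then ${\tt p}(E)=\sup_{a\in E}{\tt h}(\psi_a(D))$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $E$ be a self-similar set with the strong separation property. Then ${\tt p}(E)=+\infty$ if and only if $\dim E\ge1$.
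\end{corollary}

For $p<1$, a removable set has dimension at most $p$, and Bj\"orn \cite{B3} found removable self-similar sets of dimension greater than $0.4p$. The following example closes this gap for general sets.

\begin{example}\label{ex}
For every $p\in(0,1)$ there is a compact set $E\subset\R$ of Hausdorff dimension $p$ which is removable for $H^p$.
\end{example}

We do not prove (\ref{formula}) for arbitrary sets, and we do not expect it in that generality, since a function in $H^p(D)$ may be very large in parts of $D$ that Brownian motion rarely visits. The following case is a natural next one.

\begin{question}
Does {\rm(\ref{formula})} hold for the compact subsets of a chord-arc curve?
\end{question}

Section \ref{s2} collects known results. Section \ref{s3} contains the lemmas, the main one being Lemma \ref{key}. There we sort the scales according to the ratio of $\mu$ to harmonic measure. The region where this ratio exceeds $2^j$ has harmonic measure $O(2^{-j})$, while for bounded $M\mu$ the corresponding scales cost only a power of $j$. The idea of controlling the singular integral of harmonic measure through the Green function, and then using non-homogeneous Calder\'on--Zygmund theory, comes from the work of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{A7}. The theorems and corollaries are proved in Section \ref{s4}, and the example is constructed in Section \ref{s5}.

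\section{Preliminaries}\label{s2}

The letters $c,C$ denote positive constants, which are absolute unless we say otherwise. If $B$ is a disk, $tB$ is the concentric disk with $t$ times the radius. Measures are applied to arbitrary sets as outer measures.

\subsection{Hardy spaces and harmonic measure}\label{ss21}

Choose finite unions of closed disks $K_n$ with $K_{n+1}\subset\operatorname{int}K_n$ and $\bigcap K_n=E$. Let $D_n$ be the component of $\widehat\C\setminus K_n$ containing $\infty$, and let $\omega_n$ be its harmonic measure at $\infty$. The domains $D_n$ exhaust $D$, and $\supp\omega_n=\partial D_n$ is at a positive distance from $E$. The Green function
\begin{equation}\label{green}
g_n(z)=\int\log|z-\zeta|\,d\omega_n(\zeta)-\log\operatorname{cap}K_n
\end{equation}
is nonnegative on $\C$ and vanishes on $E$ (see \cite[ch.~4, 5]{Ra}). The mean value inequality for superharmonic functions gives
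\begin{equation}\label{hit}
\omega_n(F)\le\omega_D(\infty,F)\quad\text{for every open }F\subset D.
\end{equation}

If $f$ is holomorphic on $D$, then $\int|f|^pd\omega_n$ increases to $\|f\|_p^p$. Together with Harnack's inequality and Montel's theorem, this gives the following fact.

\begin{theorem}\label{normal}
Let $f_n$ be holomorphic on $D$, and let $\|f_n\|_{L^p(\omega_n)}$ be bounded for some $p$. Then a subsequence converges locally uniformly on $D$, and its limit $f$ satisfies $\|f\|_q\le\sup_n\|f_n\|_{L^q(\omega_n)}$ for every $q>0$.
\end{theorem}

If $H^p(D)$ contains a nonconstant function, then it contains one with
\begin{equation}\label{norm}
f(\infty)=0,\qquad f'(\infty)=1.
\end{equation}
To see this, subtract $f(\infty)$ and multiply by a suitable monomial.

\subsection{Covering theorem}

The Besicovitch--Morse theorem \cite{Mo} provides an absolute constant $N$ with the following property. If $X$ is bounded and each $x\in X$ lies in $\frac12B_x$ for some disk $B_x$, then countably many of the $B_x$ cover $X$, with no point lying in more than $N$ of them. We use it in this form.

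\begin{theorem}\label{cover}
Let $\sigma_1,\sigma_2$ be finite positive measures and let $X$ be bounded. Suppose that each $x\in X$ lies in $\frac12B_x$ for a disk $B_x$ with $\sigma_1(B_x)\le\lambda\sigma_2(B_x)$. Then $\sigma_1(X)\le N\lambda\,\sigma_2\big(\bigcup B_x\big)$.
\end{theorem}

\subsection{Cauchy transform}

For a complex measure $\nu$ of total variation $\|\nu\|$ we write $M\nu=M|\nu|$ and
\[\Ca\nu(z)=\int\frac{d\nu(\zeta)}{\zeta-z},\qquad\Ca_r\nu(z)=\int_{|\zeta-z|>r}\frac{d\nu(\zeta)}{\zeta-z},\qquad\Ca_*\nu(z)=\sup_{r>0}|\Ca_r\nu(z)|.\]
The next theorem is the only deep result needed for Theorem \ref{main}. It is due to Nazarov, Treil and Volberg and to Tolsa.

\begin{theorem}\label{T1}
Let $\tau$ be a compactly supported positive measure with bounded density with respect to area, and suppose that $|\Ca\tau|\le A$ on $\C$. Then, for every complex measure $\nu$ and every $t>0$,
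\[\tau(\{\Ca_*\nu+M\nu>t\})\le CA\|\nu\|/t.\]
\end{theorem}

We explain how this form follows from the published ones. Integrating $\Ca\tau$ around circles gives $\tau(B(z,r))\le Ar$, which implies the estimate for $M\nu$. Averaging $\Ca\tau$ over $B(z,r/2)$ then gives $|\Ca_r\tau(z)|\le CA$. Since the kernel is antisymmetric, the $T(1)$ theorem for measures of linear growth (\cite{NTV1}, \cite{T1}) shows that the truncated Cauchy operators on $L^2(\tau)$ have norm at most $CA$. This bound implies that $\Ca_*$ maps complex measures to weak $L^1(\tau)$ with norm at most $CA$ (\cite{NTV2}, \cite[ch.~2]{T3}).

\section{Auxiliary lemmas}\label{s3}

In Lemmas \ref{refl} and \ref{key} we fix $n$ and write $\omega=\omega_n$, $g=g_n$ and $S=\supp\omega$. No constant depends on $n$.

\begin{lemma}\label{refl}
Let $B$ be a disk and $\sigma=\omega|_{3B}$. Then $\Ca_*\sigma(x)\le10M\sigma(x)$ for every $x\in E\cap B$.
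\end{lemma}

\begin{proof}
Let $R$ be the radius of $B$, let $A=M\sigma(x)$ and let $r\le R$. Since $g(x)=0$ and $\omega=\sigma$ on $B(x,2R)$, Jensen's formula gives
\[\frac1{2\pi}\int_0^{2\pi}g(x+re^{i\theta})\,d\theta=\int_0^r\frac{\omega(B(x,s))}{s}\,ds\le Ar.\]
Expanding the logarithm in (\ref{green}), we also get
\[\frac1{2\pi}\int_0^{2\pi}g(x+re^{i\theta})e^{-i\theta}d\theta=-\frac r2\,\Ca_r\omega(x)-\frac1{2r}\int_{|\zeta-x|\le r}\overline{(\zeta-x)}\,d\omega(\zeta).\]
The left side has modulus at most $Ar$, because $g\ge0$, and the last term has modulus at most $Ar/2$. Hence $|\Ca_r\omega(x)|\le3A$ for $r\le R$.

For $r\ge R$ we have $|\Ca_r\sigma(x)|\le\sigma(B(x,4R))/R\le4A$. For $r<R$ we have $\Ca_r\sigma(x)=\Ca_r\omega(x)-\Ca_R\omega(x)+\Ca_R\sigma(x)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{weak}
Let $\sigma$ be a finite positive measure with compact support, and let $G$ be a nonempty bounded set at a positive distance from $\supp\sigma$. Suppose that $M\sigma+\Ca_*\sigma\le A$ on $G$. Given a complex measure $\nu$ and $t>0$, let $U$ be the union of all disks $B(x,60r)$ with $x\in G$ and $|\Ca_r\nu(x)|>t$. Then
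\[\sigma(U)\le CA\|\nu\|/t.\]
\end{lemma}

\begin{proof}
Let $d(y)=\dist(y,G)$ and let $\kappa_y$ be normalized area measure on $B(y,d(y)/2)$. The measure $\tau=\int\kappa_y\,d\sigma(y)$ has compact support and bounded density. We claim that $|\Ca\tau|\le CA$ on $\C$.

We have $\Ca\kappa_y(z)=1/(y-z)$ if $|y-z|\ge d(y)/2$, and for all $z$,
\begin{equation}\label{kappa}
|\Ca\kappa_y(z)|\le\min\Big\{\frac1{|y-z|},\frac2{d(y)}\Big\}\le\frac3{|y-z|+d(y)}\le\frac3{d(z)}.
\end{equation}
On $\overline G$ the function $\Ca\tau$ equals $\Ca\sigma$, which is continuous there and so is bounded by $A$. If $d(z)>0$, choose $x\in G$ with $r:=|z-x|\le2d(z)$. By (\ref{kappa}), the points $y$ with $|y-x|\le3r$ contribute at most $18A$ to $\Ca\tau(z)$. For the other points, $|y-z|\ge\frac23|y-x|>d(y)/2$, so that
\[\Big|\Ca\kappa_y(z)-\frac1{y-x}\Big|\le\frac{3r}{2|y-x|^2}.\]
Their contribution is therefore at most $|\Ca_{3r}\sigma(x)|+CM\sigma(x)$. This proves the claim.

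Now let $x\in G$, $|\Ca_r\nu(x)|>t$ and $w\in B(x,90r)$. The kernels of $\Ca_r\nu(x)$ and $\Ca_r\nu(w)$ are bounded by $1/r$, and for $|\zeta-w|>180r$ they differ by at most $180r/|\zeta-w|^2$. Hence $|\Ca_r\nu(x)-\Ca_r\nu(w)|\le CM\nu(w)$, and so
\[B(x,90r)\subset V:=\{\Ca_*\nu+M\nu>ct\}.\]
If $y\in B(x,60r)\cap\supp\sigma$, then $\kappa_y$ is carried by $B(x,90r)$. Thus $\sigma(U)\le\tau(V)$, and Theorem \ref{T1} completes the proof.
\end{proof}

\begin{lemma}\label{key}
Let $\mu$ be a probability measure on $E$, let $0\le\beta<1$ and $T>0$, and put $T_j=T2^{\beta j}$. Suppose that
\begin{equation}\label{hyp}
\omega(\{M\mu>T_j\})\le2^{-j-1},\qquad j=1,2,\ldots
\end{equation}
Then there is a rational function $f$, with poles in $E$, which satisfies {\rm(\ref{norm})} and
\[\|f\|_{L^p(\omega)}\le C_\beta T\sum_{j=0}^\infty(j+1)^42^{(\beta-1/p)j}\quad\text{for every }p\ge1.\]
The constant $C_\beta$ depends only on $\beta$.
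\end{lemma}

\begin{proof}
\textbf{Step 1: The exceptional sets.} Put $O_0=\C$, and for $j\ge1$ put
\[O_j=\{M\mu>T_j\}\ \cup\ \bigcup\big\{\tfrac12B:\ B\text{ is a disk with }\mu(B)>N2^{j+1}\omega(B)\big\}.\]
These sets are open and decreasing. They contain $\supp\mu$, because $\omega$ vanishes near $E$. By (\ref{hyp}) and Theorem \ref{cover},
\begin{equation}\label{small}
\omega(O_j)\le2^{-j},\qquad j\ge0.
\end{equation}

Moreover,
\begin{equation}\label{finite}
O_j\cap S=\emptyset\quad\text{for all large }j.
\end{equation}
Indeed, let $\delta=\dist(E,S)$. If $y\in S\cap\frac12B$ and $\mu(B)>0$, then $B\supset B(y,\delta/3)$, and $\omega(B(y,\delta/3))$ has a positive lower bound on $S$. This deals with the second part of $O_j$. For the first part, if $\beta>0$ we use that $M\mu\le1/\delta$ on $S$. If $\beta=0$, the open set $\{M\mu>T\}$ is $\omega$-null by (\ref{hyp}), so it misses $S$.

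For $j\ge1$ let $\rho_j(x)=\dist(x,\C\setminus O_j)$. This is finite by (\ref{small}) and positive on $\supp\mu$. Looking at a point of $\C\setminus O_j$ nearest to $x\in\supp\mu$, we see that
\begin{align}
\mu(B(x,r))&\le2T_jr\quad\text{for }r\ge\rho_j(x),\label{growth}\\
\mu(B(x,3\rho_j(x)))&\le N2^{j+1}\omega(B(x,3\rho_j(x))).\label{dom}
\end{align}

\textbf{Step 2: The good set.} Put $a_j=4N(j+1)^22^{-j}$. Let $G$ be the set of $x\in\supp\mu$ such that
\[\omega(O_j\cap B(x,r))\le a_j\,\mu(B(x,r))\quad\text{for all }j\ge0\text{ and }r>0.\]
By (\ref{small}) and Theorem \ref{cover}, the points where this fails for a given $j$ have $\mu$-measure at most $\frac14(j+1)^{-2}$. Hence $\mu(G)\ge\frac12$.

We claim that
\begin{equation}\label{dens}
M(\omega|_{O_j})\le A_j:=C_\beta T(j+1)^22^{(\beta-1)j}\quad\text{on }G.
\end{equation}
Let $x\in G$ and suppose that $B(x,r)$ meets $S$. By (\ref{finite}) there is a least $i\ge j$ with $r>\rho_{i+1}(x)$. Either $i=j$ or $B(x,r)\subset O_i$. In both cases (\ref{growth}) gives
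\[\omega(O_j\cap B(x,r))=\omega(O_i\cap B(x,r))\le a_i\,\mu(B(x,r))\le2a_iT_{i+1}r.\]
Since $\beta<1$, taking the supremum over $i\ge j$ proves (\ref{dens}).

\textbf{Step 3: One range of scales.} Let $\nu$ be a complex measure on $S$. For $x\in G$ put $s_j=s_j(x)=\rho_j(x)/20$ and
\[\Delta_0(x)=\Ca_{s_1}\nu(x),\qquad\Delta_j(x)=\int_{s_{j+1}<|\zeta-x|\le s_j}\frac{d\nu(\zeta)}{\zeta-x}\quad(j\ge1).\]
By (\ref{finite}), $\Ca\nu=\sum_{j\ge0}\Delta_j$ on $G$. We show that for $j\ge0$ and $t>0$, the set $X=\{x\in G:|\Delta_j(x)|>t\}$ satisfies
\begin{equation}\label{level}
\mu(X)\le C_\beta T(j+1)^22^{\beta j}\,\frac{|\nu|(O_j)}{t}.
\end{equation}

Let $j\ge1$. By the $5r$-covering lemma, $G$ is covered by disks $B_k=B(x_k,R_k)$ with $x_k\in G$ and $R_k=\rho_j(x_k)/10$, such that the disks $\frac15B_k$ are disjoint. On $3B_k$ we have $7R_k\le\rho_j\le13R_k$. So the disks $3B_k$ lie in $O_j$, and a comparison of areas shows that their overlap is bounded by an absolute constant. Put $\nu_k=\nu|_{3B_k}$. It is enough to prove that
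\begin{equation}\label{local}
\mu(X\cap B_k)\le C(T_j+2^jA_j)\|\nu_k\|/t.
\end{equation}

If $\|\nu_k\|>tR_k/120$, then (\ref{local}) holds, because $\mu(B_k)\le20T_jR_k$ by (\ref{growth}). Suppose therefore that $\|\nu_k\|\le tR_k/120$. Then $|\Ca_r\nu_k|\le t/2$ whenever $r\ge R_k/60$. For $x\in X\cap B_k$ we have $R_k/60<s_j<R_k$, so $\Delta_j(x)=\Ca_{s_{j+1}}\nu_k(x)-\Ca_{s_j}\nu_k(x)$. It follows that
\[|\Ca_{s_{j+1}}\nu_k(x)|>t/2\qquad\text{and}\qquad s_{j+1}<R_k/60.\]
Thus the disk $B'_x=B(x,60s_{j+1})=B(x,3\rho_{j+1}(x))$ lies in $3B_k$. With $\sigma=\omega|_{3B_k}$, inequality (\ref{dom}) reads $\mu(B'_x)\le N2^{j+2}\sigma(B'_x)$. By (\ref{dens}) and Lemma \ref{refl}, $M\sigma+\Ca_*\sigma\le11A_j$ on $G\cap B_k$. Theorem \ref{cover} and Lemma \ref{weak} now give
\[\mu(X\cap B_k)\le N^22^{j+2}\sigma\Big(\bigcup_{x\in X\cap B_k}B'_x\Big)\le C2^jA_j\|\nu_k\|/t.\]
This proves (\ref{local}).

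For $j=0$ the last argument applies directly, with $\omega$ and $\nu$ in place of $\sigma$ and $\nu_k$. Here Lemma \ref{refl} is used with a disk containing $E\cup S$. So (\ref{level}) holds for all $j\ge0$.

\textbf{Step 4: Duality.} The function
\[W=\sum_{j\ge0}(j+1)^42^{\beta j}\,\mathbf 1_{O_j}\]
is lower semicontinuous and at least $1$, and by (\ref{finite}) it is bounded on $S$. Give the space of continuous functions on $S$ the norm $\sup_S|f|/W$. Since $W$ is an increasing limit of continuous functions, the dual norm of a measure $\nu$ is $\int W\,d|\nu|$.

Consider the linear span of the functions $1/(z-x)$, $x\in E$. By the maximum principle, the functional $f\mapsto f'(\infty)$ is bounded on this span. Let $\gamma$ be its norm. The Hahn--Banach theorem gives a measure $\nu$ on $S$ with
\[\int W\,d|\nu|=\gamma\qquad\text{and}\qquad\Ca\nu(x)=1\quad\text{for all }x\in E.\]
Put $t_j=\frac12(j+1)^{-2}$. Since $\sum t_j<1$, each $x\in G$ satisfies $|\Delta_j(x)|>t_j$ for some $j$. By (\ref{level}),
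\[\frac12\le\mu(G)\le C_\beta T\sum_{j\ge0}(j+1)^42^{\beta j}|\nu|(O_j)=C_\beta T\gamma.\]
Hence the span contains a function $f$ with $f'(\infty)=1$ and $|f|\le C_\beta TW$ on $S$. Minkowski's inequality and (\ref{small}) finish the proof.
\end{proof}

The last lemma is needed only for subsets of a line. The comparison of the sides of a square in its proof is due to Benedicks \cite{Be}.

\begin{lemma}\label{shadow}
Let $E\subset\R$ and let $F,V\subset D$ be open. Suppose that each $z\in F$ lies in an open square centered at $\operatorname{Re}z$, with sides parallel to the axes, whose horizontal sides lie in $V$. Then $\omega_D(\infty,F)\le C\omega_D(\infty,V)$.
\end{lemma}

\begin{proof}
Here $g$ denotes the Green function of $D$ with pole at $\infty$, and $R^V_g$ is its reduced function on $V$. Up to a constant, $g$ is the logarithmic potential of a measure on $\R$, so $g(x+iy)$ is an increasing function of $|y|$.

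Let $z\in F$, let $Q$ be its square, and let $m$ be the minimum of $g$ on the horizontal sides. By Harnack's inequality $g\le Cm$ on these sides, and hence on $Q\setminus E$. Let $w_1$ and $w_2$ be the harmonic measures in $Q\setminus E$ of the horizontal and of the vertical sides. Let $w$ be the bounded harmonic function in $Q$ with boundary values $1$ on the horizontal sides and $-1$ on the vertical sides. By symmetry $w$ vanishes on the diagonals, so $w\le0$ on $Q\cap\R$ and $w(z)\ge0$. The maximum principle gives $w_1-w_2\ge w$ on $Q\setminus E$. Therefore $w_2(z)\le w_1(z)$, and
\[g(z)\le Cm\,(w_1(z)+w_2(z))\le2Cm\,w_1(z)\le2CR^V_g(z).\]

The capacitary potential in $D$ of a compact subset of $F$ is the Green potential $P\le1$ of a measure $\eta$ on $F$. By the symmetry of balayage (see \cite[ch.~5]{AG}),
\[P(\infty)=\int g\,d\eta\le2C\int R^V_g\,d\eta=2CR^V_P(\infty)\le2C\omega_D(\infty,V).\]
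Exhausting $F$ by compact sets proves the lemma.
\end{proof}

\section{Proofs}\label{s4}

\begin{proof}[Proof of Theorem \ref{main}]
By Frostman's lemma \cite[Theorem 8.8]{Ma}, there is a probability measure $\mu$ on $E$ with $M\mu\le T:=C/\Ha^1_\infty(E)$ everywhere. Then (\ref{hyp}) holds with $\beta=0$ for every $\omega_n$. Lemma \ref{key} gives functions $f_n$, holomorphic on $D$, which satisfy (\ref{norm}) and
\[\|f_n\|_{L^p(\omega_n)}\le CT\sum_{j\ge0}(j+1)^42^{-j/p}\le CTp^5,\qquad p\ge1.\]
Take a limit by Theorem \ref{normal} and multiply it by $\Ha^1_\infty(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $0<p<q<{\tt h}(\mu)$. By (\ref{hit}) there is a number $C_1$ such that
\begin{equation}\label{tail}
\omega_n(\{M\mu>\alpha\})\le C_1\alpha^{-q}\quad\text{for all }\alpha>0\text{ and all }n.
\end{equation}
If $p\ge1$, then (\ref{hyp}) holds with $\beta=1/q$ and $T=(2C_1)^{1/q}$. The series in Lemma \ref{key} converges because $\beta<1/p$, so Theorem \ref{normal} gives a nonconstant function in $H^p(D)$.

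If $p<1$, then
\[\int\frac{d\mu(a)}{|z-a|^p}\le p\int_0^\infty\min\{1,rM\mu(z)\}\frac{dr}{r^{p+1}}=\frac{M\mu(z)^p}{1-p}.\]
By (\ref{tail}), the integral of the right side with respect to $\omega_n$ is bounded in $n$. Fubini's theorem and monotone convergence give $\int\|\psi_a\|_p^p\,d\mu(a)<\infty$. Hence $\psi_a\in H^p(D)$ for $\mu$-almost every $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equal}]
By Theorem \ref{lower} it is enough to prove the first assertion. Let $f\in H^p(D)$ satisfy (\ref{norm}), and let $u$ be a harmonic majorant of $|f|^p$. In both cases $D=\widehat\C\setminus E$. Constants may now depend on $p$ and $L$.

\textbf{Case 1: $E$ is uniformly disconnected.} For $k\ge0$, consider the union of the closed dyadic squares of side $2^{-k}$ whose concentric triples meet $E$. It contains the $2^{-k}$-neighborhood of $E$ and lies in the $3\cdot2^{-k}$-neighborhood. Let $\Omega_k$ be the component of its complement containing $\infty$, and let $\mathcal Q_k$ be the finite family of components of $\widehat\C\setminus\Omega_k$. Every member of $\mathcal Q_{k+1}$ lies in a member of $\mathcal Q_k$, and we call it a child of that member.

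Each $Q\in\mathcal Q_k$ is a union of squares of side $2^{-k}$. Its boundary is connected, so it has diameter at most $3L2^{-k}$ and length at most $C2^{-k}$. Also $\dist(\partial Q,E)\ge2^{-k}$. By Harnack's inequality, the numbers $m(Q)=\frac1{2\pi i}\int_{\partial Q}f\,dz$ satisfy
\begin{equation}\label{flux}
|m(Q)|\le C2^{-k}\min_{\partial Q}u^{1/p}.
\end{equation}
By Cauchy's theorem, $m(Q)$ is the sum of $m$ over the children of $Q$, and $\sum_{Q\in\mathcal Q_0}m(Q)=1$.

Divide a unit mass among the members of $\mathcal Q_0$ in proportion to $|m|$. Then divide the mass of each $Q$ among its children in proportion to $|m|$, and continue. By induction the mass of $Q$ is at most $|m(Q)|$, which also shows that the division is always possible. The sets $Q\cap E$ are open and closed in $E$ and their diameters tend to zero, so we obtain a probability measure $\mu$ on $E$ with $\mu(Q)\le|m(Q)|$.

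Let $\alpha\ge1$ and $z\in F_\alpha$. Then $\mu(B(z,r))>\alpha r$ for some $r<1$. Choose $k$ with $2^{-k-1}<r\le2^{-k}$. The point $z$ and the set $E\cap B(z,r)$ lie in a single $Q\in\mathcal Q_k$, and (\ref{flux}) gives $u\ge c\alpha^p$ on $\partial Q$. So for large $\alpha$, the component $V$ of $\{u<c\alpha^p\}$ containing $\infty$ misses $F_\alpha$. The function equal to $u/(c\alpha^p)$ on $V$ and to $1$ on $D\setminus V$ is superharmonic. Hence $\omega_D(\infty,F_\alpha)\le u(\infty)/(c\alpha^p)$.

\textbf{Case 2: $E\subset\R$.} Replacing $u(z)$ by $u(z)+u(\bar z)$, we may assume that $u$ is symmetric. For an interval $I$ with center $x_I$, put
\[\phi(I)=|I|\,u(x_I+i|I|)^{1/p}.\]
We claim that $\sum\phi(I_k)\ge c$ whenever finitely many disjoint dyadic intervals $I_k$ cover $E$.

The partition of unity of Harvey and Polking \cite[Lemma 3.1]{HP} gives smooth functions $\varphi_k$, supported in $2I_k$, with $\sum\varphi_k=1$ near $E$ and $|\varphi_k^{(l)}|\le C_l|I_k|^{-l}$. Fix an integer $J\ge1/p$ and a smooth function $\chi$, supported in $[-1,1]$ and equal to $1$ near $0$. Set
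\[\Phi_k(x+iy)=\chi\Big(\frac y{|I_k|}\Big)\sum_{l=0}^J\varphi_k^{(l)}(x)\frac{(iy)^l}{l!}.\]
Then $\sum\Phi_k=1$ in a plane neighborhood of $E$, and $|\bar\partial\Phi_k|\le C|y|^J|I_k|^{-J-1}$. On the support of $\Phi_k$, Harnack's inequality in the half-planes gives
\[|f(x+iy)|\le C\Big(\frac{|I_k|}{|y|}\Big)^{1/p}\frac{\phi(I_k)}{|I_k|}.\]
By Green's formula,
\[1=|f'(\infty)|\le\frac1\pi\sum_k\iint|f|\,|\bar\partial\Phi_k|\,dx\,dy\le C\sum_k\phi(I_k),\]
as claimed.

The dyadic construction in Frostman's lemma \cite[Theorem 8.8]{Ma} applies to any positive function of the dyadic intervals. Applied to $\phi$, and combined with Harnack's inequality, it gives a probability measure $\mu$ on $E$ with
\[\mu((x-r,x+r))\le Cr\,u(x+ir)^{1/p},\qquad x\in\R,\ 0<r\le1.\]
Let $\alpha\ge1$ and $z=x+iy\in F_\alpha$. Then $\mu(B(z,r))>\alpha r$ for some $r\in(|y|,1)$. By Harnack's inequality and symmetry, the horizontal sides of the square with center $x$ and side $2r$ lie in $V=\{u>c\alpha^p\}$. Lemma \ref{shadow} now gives
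\[\omega_D(\infty,F_\alpha)\le C\omega_D(\infty,V)\le Cu(\infty)\alpha^{-p}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The number ${\tt h}(\psi_a(D))$ is the supremum of those $p$ with $\psi_a\in H^p(D)$, so it is at most ${\tt p}(E)$. Conversely, let $0<p<{\tt p}(E)$. Since $E$ is removable for $H^1$ (\cite{Hei}, \cite{Hej}), we have $p<1$. Theorem \ref{equal} gives a measure $\mu$ with ${\tt h}(\mu)>p$, and the proof of Theorem \ref{lower} gives a point $a\in E$ with $\psi_a\in H^p(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Such a set is uniformly disconnected and has positive Hausdorff measure in its dimension (see \cite[ch.~4]{Ma}). If $\dim E\ge1$, Theorem \ref{main} applies.

Conversely, suppose that $E$ is not removable for $H^p$, and use the notation of Case 1 above. If $Q'$ is a child of $Q\in\mathcal Q_k$, then $\partial Q'$ is joined to $\partial Q$ by a path in $Q\cap\overline\Omega_{k+1}$, and this path stays at distance at least $2^{-k-1}$ from $E$. By Harnack's inequality, $\max_{\partial Q'}u\le2^b\max_{\partial Q}u$, where $b$ depends only on $L$. Then (\ref{flux}) gives $\mu(B(z,r))=O(r^{1-b/p})$ uniformly in $z$, so $\dim E\ge1-b/p$. If ${\tt p}(E)=+\infty$, it follows that $\dim E\ge1$.
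\end{proof}

\section{Example}\label{s5}

We want a set on which harmonic measure is spread almost evenly at a sparse sequence of scales. We obtain it by splitting each interval into a very large number of equally spaced pieces.

\begin{proof}[Proof of Example \ref{ex}]
\textbf{Step 1: The set.} Fix numbers $0<p_1<p_2<\cdots$ tending to $p$. Put $E_0=[0,1]$ and $N_0=\ell_0=1$. Suppose that $E_{n-1}$ consists of $N_{n-1}$ disjoint closed intervals of length $\ell_{n-1}$. Divide each of them into $k_n$ cells of length $d_n=\ell_{n-1}/k_n$, and put
\[N_n=k_nN_{n-1},\qquad\ell_n=N_n^{-1/p_n}.\]
Since $p_n<p<1$, we can take $k_n$ so large that
\begin{equation}\label{choice}
8\ell_n\le d_n\qquad\text{and}\qquad\ell_n^p\log(1/\ell_n)\le d_n/n.
\end{equation}
Let $E_n$ be the union of the closed intervals of length $\ell_n$ concentric with the cells, and let $E=\bigcap E_n$.

\textbf{Step 2: The dimension.} Since $N_n\ell_n^p\le1$, we have $\dim E\le p$. Let $\mu$ be the measure on $E$ which gives mass $1/N_n$ to each interval of $E_n$. For $n\ge2$ and $\ell_n\le r\le\ell_{n-1}$,
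\[\mu(B(x,r))\le\frac C{N_n}\Big(1+\frac r{d_n}\Big)=C\big(\ell_n^{p_n}+r\,\ell_{n-1}^{p_{n-1}-1}\big)\le Cr^{p_{n-1}}.\]
Hence $\dim E=p$.

\textbf{Step 3: Removability.} Fix $n$. Let $x_j$ be the centers of the intervals of $E_n$, let $B_j=B(x_j,\ell_n)$, and let $w_j$ be the harmonic measure of $\partial B_j$ in $\widehat\C\setminus\bigcup_k\overline B_k$. Comparison with the annulus $\ell_n<|z-x_j|<d_n/2$ gives
\[w_j(x_j+id_n/4)\ge\frac{\log2}{\log(1/\ell_n)}.\]
Applying Harnack's inequality in $\{|z|>3/2\}$ and in $\{\operatorname{Im}z>\ell_n\}$, and then (\ref{choice}), we obtain
\[w_j(\infty)\ge c\,w_j(x_j+2i)\ge\frac{c\,d_n}{\log(1/\ell_n)}\ge c\,n\,\ell_n^p.\]

Suppose that $f\in H^p(D)$ satisfies (\ref{norm}), and let $u$ be a harmonic majorant of $|f|^p$. Each circle $\partial B_j$ is at distance at least $\ell_n/2$ from $E$. By Cauchy's theorem, the inequality $p<1$ and Harnack's inequality,
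\[1\le\Big(\sum_j\ell_n\max_{\partial B_j}|f|\Big)^p\le C\ell_n^p\sum_j\min_{\partial B_j}u\le\frac Cn\sum_jw_j(\infty)\min_{\partial B_j}u\le\frac{Cu(\infty)}n.\]
This is false for large $n$. Therefore $E$ is removable for $H^p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical Potential Theory}, Springer, 2001.

\bibitem{A7} J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016), 703--728.

\bibitem{Be} M. Benedicks, \emph{Positive harmonic functions vanishing on the boundary of certain domains in $\R^n$}, Ark. Mat. 18 (1980), 53--72.

\bibitem{B1} A. Bj\"orn, \emph{Removable singularities for Hardy spaces}, Complex Variables Theory Appl. 35 (1998), 1--25.

\bibitem{B2} A. Bj\"orn, \emph{Removable singularities on rectifiable curves for Hardy spaces of analytic functions}, Math. Scand. 83 (1998), 87--102.

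\bibitem{B3} A. Bj\"orn, \emph{Removable singularities for $H^p$ spaces of analytic functions, $0<p<1$}, Ann. Acad. Sci. Fenn. Math. 26 (2001), 155--174.

\bibitem{Ca} A. P. Calder\'on, \emph{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1324--1327.

\bibitem{Da} G. David, \emph{Unrectifiable $1$-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana 14 (1998), 369--479.

\bibitem{Es} M. Ess\'en, \emph{On analytic functions which are in $H^p$ for some positive $p$}, Ark. Mat. 19 (1981), 43--51.

\bibitem{Ga} J. Garnett, \emph{Positive length but zero analytic capacity}, Proc. Amer. Math. Soc. 24 (1970), 696--699.

\bibitem{Han} L. J. Hansen, \emph{Hardy classes and ranges of functions}, Michigan Math. J. 17 (1970), 235--248.

\bibitem{HP} R. Harvey and J. Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970), 39--56.

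\bibitem{Has} M. Hasumi, \emph{Hardy classes on plane domains}, Ark. Mat. 16 (1978), 213--227.

\bibitem{Hei} M. Heins, \emph{Hardy Classes on Riemann Surfaces}, Lecture Notes in Math. 98, Springer, 1969.

\bibitem{Hej} D. A. Hejhal, \emph{Classification theory for Hardy classes of analytic functions}, Ann. Acad. Sci. Fenn. Ser. A I 566 (1973).

\bibitem{Ka} C. Karafyllia, \emph{On the Hardy number of a domain in terms of harmonic measure and hyperbolic distance}, Ark. Mat. 58 (2020), 307--331.

\bibitem{KS} Y. C. Kim and T. Sugawa, \emph{Hardy spaces and unbounded quasidisks}, Ann. Acad. Sci. Fenn. Math. 36 (2011), 291--300.

\bibitem{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem{Mo} A. P. Morse, \emph{Perfect blankets}, Trans. Amer. Math. Soc. 61 (1947), 418--442.

\bibitem{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{Cauchy integral and Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices 1997, no. 15, 703--726.

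\bibitem{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices 1998, no. 9, 463--487.

\bibitem{Ok} B. {\O}ksendal, \emph{Removable singularities for $H^p$ and for analytic functions with bounded Dirichlet integral}, Math. Scand. 60 (1987), 253--272.

\bibitem{Pa} M. Parreau, \emph{Sur les moyennes des fonctions harmoniques et analytiques et la classification des surfaces de Riemann}, Ann. Inst. Fourier (Grenoble) 3 (1951), 103--197.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge Univ. Press, 1995.

\bibitem{Ru} W. Rudin, \emph{Analytic functions of class $H_p$}, Trans. Amer. Math. Soc. 78 (1955), 46--66.

\bibitem{T1} X. Tolsa, \emph{Littlewood--Paley theory and the $T(1)$ theorem with non-doubling measures}, Adv. Math. 164 (2001), 57--116.

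\bibitem{T2} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003), 105--149.

\bibitem{T3} X. Tolsa, \emph{Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calder\'on--Zygmund Theory}, Progress in Mathematics 307, Birkh\"auser, 2014.

\end{thebibliography}
\end{document}
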